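\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{claim}{}[section]
\newtheorem{defn}[claim]{Definition}
\newtheorem{thm}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{remark}[claim]{Remark}
\newtheorem{prop}[claim]{Proposition}
\newtheorem{cor}[claim]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nc}[1]{#1_{\mathrm{nc}}}

\title[Bianalytic maps onto convex domains]{On the fully matricial bianalytic maps onto convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bianalytic maps between non-commutative domains when the target is matrix convex. At the first level such maps are abundant, by the Riemann mapping theorem. We show that in the fully matricial sense they are rigid. Up to affine changes of variables, every bianalytic map between matrix convex domains without complex lines, over arbitrary Banach spaces, is the map $X\mapsto X(1-X)^{-1}$ of an associative algebra. We also describe the pairs of domains that occur. For free spectrahedra this proves a conjecture of Augat, Helton, Klep and McCullough. In addition, we show that a bianalytic map from a bounded free semialgebraic domain onto a matrix convex domain is rational, and that its range is a free spectrahedron.
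\end{abstract}

\maketitle

\section{Introduction}

For a complex Banach space $V$, let $\nc V=\coprod_{n\ge1}M_n(V)$, where $M_n(V)$ carries the product topology. A \emph{domain} is a set $\cD=\coprod_n\cD_n\subseteq\nc V$ which is closed under direct sums and unitary conjugations and whose levels $\cD_n$ are nonempty, open and connected. After a translation we may assume that $0\in\cD_1$, and we always do so. The domain is \emph{matrix convex} if $\alpha^*X\alpha\in\cD_m$ for all $X\in\cD_n$ and all isometries $\alpha\in M_{n,m}(\C)$.

A map $f\colon\cD\to\nc{V'}$ is \emph{fully matricial} (or free analytic) if it sends each $\cD_n$ holomorphically into $M_n(V')$ and
\[
f(X\oplus Y)=f(X)\oplus f(Y),\qquad f(SXS^{-1})=Sf(X)S^{-1}
\]
whenever $S$ is an invertible scalar matrix and $X,Y,SXS^{-1}\in\cD$. It is \emph{bianalytic} if it is a bijection onto a domain and its inverse is fully matricial too. If $f(0)=0$, there are bounded $k$-linear maps $f_k\colon V^k\to V'$ such that, for every $n$ and all $X=[x_{ij}]$ near $0\in M_n(V)$,
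\begin{equation}\label{taylor}
f(X)_{ij}=\sum_{k\ge1}\ \sum_{i_1,\dots,i_{k-1}}f_k(x_{ii_1},x_{i_1i_2},\dots,x_{i_{k-1}j})
\end{equation}
(see \cite[Chapter 7]{KVV} and \cite{V}). In particular, for small $v_1,\dots,v_k$, the vector $f_k(v_1,\dots,v_k)$ is the upper right entry of $f(X)$, where
\begin{equation}\label{shift}
X=\begin{bmatrix}0&v_1&&\\&\ddots&\ddots&\\&&0&v_k\\&&&0\end{bmatrix}\in M_{k+1}(V).
\end{equation}

Linear maps and representations will be applied to matrices entrywise. A bounded linear map $\Lambda\colon V\to B(\cH)$ defines the matrix convex domain
\[
\cD_\Lambda=\{X\in\nc V:\ 1+\Lambda(X)+\Lambda(X)^*>0\},
\]
where $>0$ means positive and invertible. When $V$ and $\cH$ are finite dimensional, $\cD_\Lambda$ is an (open) \emph{free spectrahedron}. A bounded associative product $\circ$ on $V$ turns each $M_n(V)$ into an algebra. The map
\[
X\longmapsto X(1-X)^{-1}=X+X\circ X+X\circ X\circ X+\cdots,
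\]
computed in the unitization, is the \emph{convexotonic map} of $(V,\circ)$.

Any two bounded convex planar domains are conformally equivalent, so at the first level convexity does not force a bianalytic map to have any particular form. The fully matricial problem comes from the wish to make a dimension-free matrix inequality convex by a change of variables; see \cite{HKM1}. Maps between non-commutative balls were studied in \cite{HKMS,Po,MT}. Augat, Helton, Klep and McCullough \cite{AHKM} discovered that convexotonic maps send $\cD_A$ onto $\cD_{CA}$ for suitable $A$ and unitary $C$. They conjectured that, up to affine maps, there are no other bianalytic maps between bounded free spectrahedra, and they proved this under genericity and irreducibility conditions on the two pencils. The case in which one domain is the unit ball of a space of matrices is treated in \cite{HKMV}, and automorphisms of certain Reinhardt spectrahedra in \cite{McT}. As far as we know, the general conjecture has remained open.

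We prove this conjecture (Corollary \ref{conj}). In fact, we classify the bianalytic maps between arbitrary matrix convex domains without complex lines, with no assumption of finite dimension, boundedness, irreducibility or boundary regularity (Theorem \ref{main}). We then allow a non-convex source. If a bounded free semialgebraic domain can be mapped bianalytically onto a matrix convex one, we show that the map is rational and that the target is a free spectrahedron (Theorem \ref{change}). For the identity map, this is essentially the theorem of Helton and McCullough \cite{HM} on convex free semialgebraic sets.

The proof has some parallels with the work of Belinschi, Popa and Vinnikov \cite{BPV} on operator-valued central limit laws. They recover scalar relations between these laws by passing to fully matricial extensions, whose values at the matrices \eqref{shift} carry all mixed moments. Boolean convolution is handled through the additivity of $b-F_\mu(b)$. Finally, Stinespring's theorem leads from general variances to those of the form $b\mapsto aba$, for which one computes with the twisted product $wa^{-1}w$. Here we attach moments and an additive transform of Boolean type to a function that defines a domain. We recover the moments from zigzag versions of \eqref{shift}, and a dilation argument then produces a twisted product on $V$.

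The remainder of this section introduces defining functions. The second section shows that they are essentially unique, and that on a semialgebraic domain they are essentially rational. The third section applies this to bianalytic maps.

\subsection{Pencils and defining functions}

Every matrix convex domain $\cD$ has the form $\cD_\Lambda$. Indeed, by the separation theorem of Effros and Winkler \cite[Theorem 5.4]{EW}, for each $X\in M_n(V)$ outside $\overline{\cD_n}$ there is a bounded linear map $\varphi\colon V\to M_n(\C)$ with $\Re\varphi(Y)\le1$ for all $Y\in\cD$ and $\Re\varphi(X)\not\le1$. These maps are uniformly bounded, because $\cD_1$ contains a ball. If $\Lambda$ is the direct sum of the maps $-\varphi/2$, then $\overline\cD=\{1+\Lambda+\Lambda^*\ge0\}$, and hence $\cD=\bigcup_{0<r<1}r\overline\cD=\cD_\Lambda$. Note that $\Lambda$ is injective exactly when $\cD_1$ contains no complex line.

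Whenever $1+\Lambda(X)$ is invertible, put
\[
F_\Lambda(X)=\Lambda(X)[1+\Lambda(X)]^{-1}.
\]
This is the case on $\overline{\cD_\Lambda}$, where $\Re(1+\Lambda(X))\ge\frac12$. Since $(1+\Lambda)^*(1+\Lambda)-\Lambda^*\Lambda=1+\Lambda+\Lambda^*$, we have
\begin{equation}\label{cayley}
X\in\cD_\Lambda\iff 1+\Lambda(X)\text{ is invertible and }\|F_\Lambda(X)\|<1.
\end{equation}

\begin{defn}
A \emph{defining function} of a domain $\cD$ is a fully matricial map $E\colon\cD\to\nc{B(\cH)}$ with $E(0)=0$ such that, for all $X\in\cD_n$ and all invertible $S\in M_n(\C)$,
\[
SXS^{-1}\in\cD\iff\|SE(X)S^{-1}\|<1.
\]
\end{defn}

By \eqref{cayley}, $F_\Lambda$ is a defining function of $\cD_\Lambda$. If $f\colon\cD\to\cD_\Lambda$ is bianalytic and $f(0)=0$, then $F_\Lambda\circ f$ is a defining function of $\cD$. This is because both $f$ and $f^{-1}$ respect similarities, so that $SXS^{-1}\in\cD$ if and only if $Sf(X)S^{-1}\in\cD_\Lambda$.

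Now let $V=\C^g$, and let $p$ be a self-adjoint polynomial with matrix coefficients in the non-commuting variables $x_1,\dots,x_g,x_1^*,\dots,x_g^*$, with $p(0)>0$. The \emph{free semialgebraic domain} $\cG$ of $p$ has as its $n$-th level the connected component of $0$ in $\{X\in M_n(V):p(X)>0\}$. Repeated use of the identity $\det(a+bc)=\det\left[\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right]$ (Higman's trick) gives a matrix polynomial $L_0$ of degree at most one with $L_0(0)=1$ and $\det L_0(X)=\det(p(0)^{-1}p(X))$. Then $L=\left[\begin{smallmatrix}0&L_0\\L_0^*&0\end{smallmatrix}\right]$ has the form
\begin{equation}\label{L}
L(X)=J-\Gamma(X)-\Gamma(X)^*,\qquad J=J^*=J^{-1}\in M_d(\C),
\end{equation}
with $\Gamma\colon V\to M_d(\C)$ linear. The matrix $L(X)$ is invertible for $X\in\cG$ and singular at every boundary point of $\cG$.

\section{Moments and uniqueness of defining functions}

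\subsection{The moments and the Boolean transform}

Fix a domain $\cD$ and a fully matricial map $E\colon\cD\to\nc{B(\cH)}$ with $E(0)=0$ and $\|E(Y)\|<1$ for all $Y\in\cD$. Let $\cS_E\subseteq B(\cH)$ be the closed span of the entries of all $E(Y)$. It is also the closed span of the operators $E_k(v_1,\dots,v_k)$. One inclusion follows from \eqref{shift}, and the other from \eqref{taylor} and the identity theorem.

For $s\in B(\cH)$ put
\[
\hat s=\begin{bmatrix}0&s\\0&0\end{bmatrix}\in M_2(B(\cH)).
\]
We apply $s\mapsto\hat s$ to matrices entrywise, and for a square matrix $s$ we write $\tilde s=\hat s+\hat s^*$. Let $\cC_E$ be the C$^*$-algebra, possibly without unit, generated by $\{\hat s:s\in\cS_E\}$. A representation $\pi$ of $\cC_E$ will be called \emph{norming} if
\[
\|\pi(\hat E(Y))\|=\|E(Y)\|\qquad\text{for all }Y\in\cD.
\]

A \emph{word} is a formal string $\gamma=v_1^{\epsilon_1}\cdots v_N^{\epsilon_N}$ with $N\ge1$, $v_k\in V$ and $\epsilon_k\in\{1,*\}$. Split it into maximal runs of equal exponents. Replace each run $v_k\cdots v_l$ by $\hat E_{l-k+1}(v_k,\dots,v_l)$, and each run $v_k^*\cdots v_l^*$ by $\hat E_{l-k+1}(v_l,\dots,v_k)^*$. The resulting product $E[\gamma]$ is a \emph{moment} of $E$. Since $\hat s\hat s'=0$ for all $s,s'$,
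\begin{equation}\label{mult}
E[\gamma]E[\gamma']=\begin{cases}E[\gamma\gamma']&\text{if the exponents at the junction differ,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Thus the moments span a dense $*$-subalgebra of $\cC_E$.

A \emph{border of size $n$} is a quadruple $T=(Y,U,W,Z)$ with $Y\in\cD_r$ for some $r$, $U\in M_{n,r}(V)$, $W\in M_{r,n}(V)$ and $Z\in M_n(V)$. For $t>0$ and borders $T,T'$ of the same size, set
\[
tT=(Y,\sqrt t\,U,\sqrt t\,W,tZ),\qquad
T\uplus T'=\Bigl(Y\oplus Y',\begin{bmatrix}U&U'\end{bmatrix},\begin{bmatrix}W\\W'\end{bmatrix},Z+Z'\Bigr),
\]
and
\[
X_T=\begin{bmatrix}0&U&Z\\0&Y&W\\0&0&0\end{bmatrix}\in M_{n+r+n}(V).
\]
We have $X_{tT}=S_tX_TS_t^{-1}$ with $S_t=t^{1/2}1_n\oplus1_r\oplus t^{-1/2}1_n$, and $X_{tT}\to0\oplus Y\oplus0\in\cD$ as $t\to0$. We may therefore define $E(X_T)=S_t^{-1}E(X_{tT})S_t$ for any small $t$. For fixed $n$ and $r$, this is a holomorphic function of $T$ on a connected open set. By \eqref{taylor} near $0$, and hence everywhere,
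\[
E(X_T)=\begin{bmatrix}0&u&z\\0&y&w\\0&0&0\end{bmatrix},\qquad y=E(Y).
\]
The \emph{Boolean transform} of $E$ is the Schur complement
\begin{equation}\label{Q}
Q_E(T)=\tilde z+(\hat u+\hat w^*)(1-\tilde y)^{-1}(\hat u+\hat w^*)^*.
\end{equation}
It is a self-adjoint element of $M_n(\cC_E)$, because $\|y\|<1$. The name refers to part (1) of the next lemma: gluing two borders along their outer blocks is the analogue of Boolean convolution. We denote by $q_+$ the positive part of a self-adjoint element $q$.

\begin{lemma}\label{bool}
With the notation above, the following hold.
\begin{enumerate}
\item $Q_E(T\uplus T')=Q_E(T)+Q_E(T')$ and $Q_E(tT)=tQ_E(T)$.
\item If $T=(Y,Y,Y,Y)$ and $\pi$ is a representation of $\cC_E$, then
\[
\|\pi(Q_E(T))_+\|=\frac{\|\pi(\hat E(Y))\|}{1-\|\pi(\hat E(Y))\|}.
\]
\item If $E$ is a defining function, then $X_T\in\cD$ if and only if $\|Q_E(T)_+\|<1$.
\end{enumerate}
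\end{lemma}

\begin{proof}
By \eqref{taylor} and analytic continuation, the blocks $(y,u,w,z)$ behave under $\uplus$ and under scaling exactly as $(Y,U,W,Z)$ do. This gives (1).

For the same reason, $u=w=z=y$ when $T=(Y,Y,Y,Y)$. Then $Q_E(T)=\tilde y(1-\tilde y)^{-1}$. As $\pi(\hat y)^2=0$, the top of the spectrum of $\pi(\tilde y)$ is $\|\pi(\hat y)\|$, and (2) follows.

For (3), recall that $X_T$ is similar to a point of $\cD$. So $X_T\in\cD$ if and only if $\left[\begin{smallmatrix}u&z\\y&w\end{smallmatrix}\right]$ has norm less than $1$. After a permutation, the self-adjoint dilation of this matrix is
\[
\Delta=\begin{bmatrix}\tilde z&\hat u+\hat w^*\\\hat u^*+\hat w&\tilde y\end{bmatrix}.
\]
The norm condition thus reads $1-\Delta>0$. Since $1-\tilde y>0$, this is equivalent to $1-Q_E(T)>0$.
\end{proof}

The next lemma recovers the moments from the transform. For $\zeta\in\C^N$ we write $\zeta^\gamma=\prod_k\zeta_k^{\epsilon_k}$, where $\zeta_k^*=\overline{\zeta_k}$.

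\begin{lemma}\label{zigzag}
Let $\gamma$ be a word of length $N$ and let $1\le i,j\le n$. There are borders $T(\zeta)$ of size $n$, defined for $\zeta$ near $0\in\C^N$, such that $Q_E(T(\zeta))$ is a convergent power series in $\zeta,\overline\zeta$ in which the coefficient of $\zeta^\gamma$ is $e_{ij}\otimes E[\gamma]$. Consequently, the elements $Q_E(T)$ span a dense subspace of $M_n(\cC_E)$.
\end{lemma}

\begin{proof}
Take $r=\max(N-1,1)$. Call the indices of the first and third blocks of $X_T$ \emph{outer}, and those of the middle block \emph{inner}. Choose indices $a_0,\dots,a_N$ as follows:
\begin{itemize}
\item for $0<k<N$, $a_k$ is the $k$-th inner index;
\item $a_0$ is the $i$-th index of the first block if $\epsilon_1=1$, and of the third block otherwise;
\item $a_N$ is the $j$-th index of the third block if $\epsilon_N=1$, and of the first block otherwise.
\end{itemize}
Draw the $k$-th arrow from $a_{k-1}$ to $a_k$ if $\epsilon_k=1$, and from $a_k$ to $a_{k-1}$ if $\epsilon_k=*$. Let $X(\zeta)$ be the sum over $k$ of the matrices with the single entry $\zeta_kv_k$ in the position (tail, head) of the $k$-th arrow. For small $\zeta$, this matrix has the form $X_{T(\zeta)}$.

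By \eqref{taylor}, each entry of $E(X(\zeta))$ is a sum over oriented paths. Now expand $(1-\tilde y)^{-1}$ in \eqref{Q} as a geometric series and use $\hat s\hat s'=0$. We find that $Q_E(T(\zeta))$ is a sum over the walks that begin and end at outer indices and otherwise visit only inner ones. A step along the $k$-th arrow contributes the factor $\zeta_k$ and the letter $v_k$. A step against it contributes $\overline{\zeta_k}$ and the letter $v_k^*$. Each walk appears once, split into its maximal runs, and its operator weight is the moment of the word that it spells. The weight sits in the entry given by the positions of the two endpoints within their blocks.

A walk contributes to $\zeta^\gamma$ only if it uses each arrow exactly once, going from $a_{k-1}$ to $a_k$. Since it starts at an outer index, it must be $a_0,a_1,\dots,a_N$. Its weight is $e_{ij}\otimes E[\gamma]$.

The last assertion follows because the coefficients of a convergent series lie in the closed span of its values.
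\end{proof}

\subsection{Two defining functions of the same domain}

A defining function can be enlarged by redundant summands. For instance, $X$ and $X\oplus X^2$ both define the domain $\{\|X\|<1\}$ in $\nc\C$. The following theorem shows that any two defining functions have a common part which carries their norm. It is a non-linear counterpart of the uniqueness theorem for minimal pencils in \cite{HKM2}, and it is in the spirit of Arveson's boundary theory \cite{Ar}.

We shall use the fact that, for a self-adjoint element $q$ of a C$^*$-algebra, $\|q_+\|$ is the maximum of $\omega(q)$ over the weak$^*$ compact set of \emph{quasi-states}, that is, positive functionals of norm at most $1$.

\begin{thm}\label{unique}
Let $F$ and $G$ be defining functions of a domain $\cD$. There are norming representations $\pi_F$ of $\cC_F$ and $\pi_G$ of $\cC_G$, on the same Hilbert space $\cK$, such that
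\[
\pi_F(\hat F(Y))=\pi_G(\hat G(Y)),\qquad Y\in\cD.
\]
If $\cC_F$ or $\cC_G$ is finite dimensional, then $\cK$ can be taken finite dimensional.
\end{thm}

\begin{proof}
Put $E=F\oplus G$, so that $\cC_E\subseteq\cC_F\oplus\cC_G$. Let $\cI_1$ and $\cI_2$ be the kernels of the coordinate projections of $\cC_E$ onto $\cC_F$ and $\cC_G$. Let $\pi$ be a faithful representation of $\cC_E/(\cI_1+\cI_2)$, chosen finite dimensional if this quotient is. Then $\pi$ induces representations $\pi_F$ and $\pi_G$ which satisfy the displayed identity. It remains to prove that they are norming.

By Lemma \ref{bool}(1) and (3), for every border $T$ and every $t>0$,
\[
t\|Q_F(T)_+\|<1\iff X_{tT}\in\cD\iff t\|Q_G(T)_+\|<1.
\]
So the two norms have a common value $\rho(T)$. Fix $n$, and for $l=1,2$ let $\Sigma_l$ be the set of quasi-states of $M_n(\cC_E)$ that vanish on $M_n(\cI_l)$. For borders of size $n$ we then have
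\begin{equation}\label{support}
\rho(T)=\max_{\omega\in\Sigma_1}\omega(Q_E(T))=\max_{\omega\in\Sigma_2}\omega(Q_E(T)).
\end{equation}

Let $T_0,\dots,T_m$ be borders of size $n$, and let $\delta>0$. By \eqref{support} and Lemma \ref{bool}(1), the function
\[
h(t)=\rho(t_0T_0\uplus\dots\uplus t_mT_m),\qquad t\in(0,\infty)^{m+1},
\]
is convex. Hence it is differentiable on a dense set. Let $t$ be a point of differentiability, and let $\omega_l\in\Sigma_l$ attain the maximum in \eqref{support} at $t$. The linear function $s\mapsto\sum_ks_k\omega_l(Q_E(T_k))$ lies below $h$ and touches it at $t$, so its gradient is $\nabla h(t)$. If $t$ is close enough to $(1,0,\dots,0)$, we obtain
\[
\omega_1(Q_E(T_k))=\omega_2(Q_E(T_k))\quad(0\le k\le m),\qquad\omega_1(Q_E(T_0))\ge\rho(T_0)-\delta.
\]

Keep $T_0$ fixed and let $T_1,\dots,T_m$ and $\delta$ vary. The conditions above define nonempty closed subsets of the compact set $\Sigma_1\times\Sigma_2$, and these subsets have the finite intersection property. So there is a pair $(\omega_1,\omega_2)$ which agrees on every $Q_E(T)$ and satisfies $\omega_1(Q_E(T_0))=\rho(T_0)$. By Lemma \ref{zigzag}, $\omega_1=\omega_2$. This quasi-state vanishes on $M_n(\cI_1+\cI_2)$, and therefore
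\[
\|\pi(Q_E(T_0))_+\|\ge\rho(T_0).
\]
Now take $Y\in\cD_n$ and $T_0=(Y,Y,Y,Y)$. Lemma \ref{bool}(2) gives $\|\pi(\hat E(Y))\|\ge\|F(Y)\|=\|G(Y)\|$. The opposite inequality holds for every representation.
\end{proof}

\subsection{Defining functions of a semialgebraic domain}

A fully matricial map between finite dimensional spaces is called \emph{rational} if, near $0$, its coordinates are given by non-commutative rational expressions that are regular at $0$.

\begin{thm}\label{rational}
Let $E$ be a defining function of a free semialgebraic domain $\cG$. Then $\cC_E$ has a finite dimensional norming representation $\pi$ such that $X\mapsto\pi(\hat E(X))$ is rational.
\end{thm}

\begin{proof}
Let $L$ be the pencil \eqref{L}, and put $\mathbf J=J\oplus J$. For a border $T$, the Schur complement of $L(Y)$ in $L(X_T)$ is $\mathbf J-P(T)$, where
\[
P(T)=\begin{bmatrix}0&\Gamma(Z)\\\Gamma(Z)^*&0\end{bmatrix}
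+\begin{bmatrix}\Gamma(U)\\\Gamma(W)^*\end{bmatrix}L(Y)^{-1}\begin{bmatrix}\Gamma(U)^*&\Gamma(W)\end{bmatrix}.
\]
We regard $P(T)$ as an element of $M_n(M_{2d}(\C))$. It is self-adjoint, and $P(T\uplus T')=P(T)+P(T')$ and $P(tT)=tP(T)$.

Put $\rho(T)=\|Q_E(T)_+\|$. If $\rho(T)>0$ and $t=1/\rho(T)$, then $X_{tT}$ is a boundary point of $\cG$, by Lemma \ref{bool}. So $L(X_{tT})$ is singular. In all cases, therefore,
\begin{equation}\label{eigen}
\rho(T)\in\{0\}\cup\operatorname{spec}(\mathbf JP(T)).
\end{equation}

For a word $\gamma=v_1^{\epsilon_1}\cdots v_N^{\epsilon_N}$, define
\[
L[\gamma]=e_{\alpha\beta}\otimes J\Gamma(v_1)^{\epsilon_1}\cdots J\Gamma(v_N)^{\epsilon_N}\in M_2(\C)\otimes M_d(\C).
\]
Here $\alpha=1$ if $\epsilon_1=1$ and $\alpha=2$ otherwise, while $\beta=2$ if $\epsilon_N=1$ and $\beta=1$ otherwise. Expanding $L(Y)^{-1}$ in a geometric series writes $P(T(\zeta))$ as a sum over the same walks as in Lemma \ref{zigzag}. Hence the coefficient of $\zeta^\gamma$ in $\mathbf JP(T(\zeta))$ is $e_{ij}\otimes L[\gamma]$.

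The matrices $L[\gamma]$ multiply according to the rule \eqref{mult}. It follows that the closure $\cI$ of the space of finite sums
\[
\Bigl\{\sum c_\gamma E[\gamma]:\ \sum c_\gamma L[\gamma]=0\Bigr\}
\]
is a two-sided ideal of finite codimension in $\cC_E$. Let $\pi$ be a faithful finite dimensional representation of $\cC_E/\cI$. There is a linear map $\theta$ with $\pi(E[\gamma])=\theta(L[\gamma])$ for all $\gamma$. Applying this to the words without stars, we get for small $X$
\[
\pi(\hat E(X))=\theta\Bigl(e_{12}\otimes\bigl([1-J\Gamma(X)]^{-1}-1\bigr)\Bigr),
\]
which is rational.

To see that $\pi$ is norming, let $T_0,\dots,T_m$ be borders of size $n$, and define $h(t)=\rho(t_0T_0\uplus\dots\uplus t_mT_m)$ as before. Fix $t\in(0,\infty)^{m+1}$ and a quasi-state $\omega$ of $M_n(\cC_E)$ with $\sum_kt_k\omega(Q_E(T_k))=h(t)$. Suppose that $s\in\mathbb R^{m+1}$ satisfies $\sum_ks_kP(T_k)=0$. By \eqref{eigen}, the continuous function $\varepsilon\mapsto h(t+\varepsilon s)$ takes only finitely many values near $\varepsilon=0$, so it is constant there. Since it dominates $h(t)+\varepsilon\sum_ks_k\omega(Q_E(T_k))$, we conclude that $\sum_ks_k\omega(Q_E(T_k))=0$.

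Choose $t$ close to $(1,0,\dots,0)$ and use compactness as in Theorem \ref{unique}. This gives a quasi-state $\omega$ with $\omega(Q_E(T_0))=\rho(T_0)$ such that every real linear relation among the matrices $P(T)$ also holds among the numbers $\omega(Q_E(T))$. The same is true of complex relations, because the $P(T)$ are self-adjoint. Hence there is a linear functional $\ell$ on $M_n(M_{2d}(\C))$ with
\[
\omega(Q_E(T))=\ell(\mathbf JP(T))
\]
for all borders $T$ of size $n$. Comparing the coefficients of $\zeta^\gamma$ gives $\omega(e_{ij}\otimes E[\gamma])=\ell(e_{ij}\otimes L[\gamma])$. So $\omega$ vanishes on $M_n(\cI)$, and $\|\pi(Q_E(T_0))_+\|\ge\rho(T_0)$. Lemma \ref{bool}(2) completes the proof.
\end{proof}

\section{Bianalytic maps onto convex domains}

So far convexity has not been used. It enters through the special form of $F_\Lambda$, which survives in every representation. A product $ss'$ is then replaced by a twisted product with a single contraction in the middle. Such products are familiar from the theory of quasi-multipliers of Kaneda and Paulsen \cite{KP}.

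For a contraction $c$ on $\cK$, let
\[
\Theta_c=\begin{bmatrix}c&(1-cc^*)^{1/2}\\(1-c^*c)^{1/2}&-c^*\end{bmatrix}
\]
be its Halmos unitary dilation. If $\iota\colon\cK\to\cK\oplus\cK$ is the inclusion of the first summand, then $\iota^*\Theta_c\iota=c$.

\begin{prop}\label{dilation}
Let $\Lambda\colon V\to B(\cH)$ be bounded and linear, let $F=F_\Lambda$, and let $\pi$ be a norming representation of $\cC_F$ on $\cK$. Put $\lambda(v)=\pi(\hat\Lambda(v))$ and $R(X)=\pi(\hat F(X))$. Then there is a contraction $c$ on $\cK$ such that, for all $X\in\cD_\Lambda$,
\begin{equation}\label{mobius}
R(X)=\lambda(X)[1+c\lambda(X)]^{-1},\qquad\lambda(X)=R(X)[1-cR(X)]^{-1}.
\end{equation}
Moreover, $\cD_\Lambda=\cD_A$, where $A(v)=\Theta_c\iota\lambda(v)\iota^*$.
\end{prop}

\begin{proof}
Note first that $\Lambda(v)=F_1(v)\in\cS_F$, so $\lambda$ is well defined. By Arveson's theorem, $\pi$ extends to a completely positive contraction $\Phi\colon M_2(B(\cH))\to B(\cK)$. Since $\Phi$ is multiplicative on $\cC_F$, Stinespring's theorem gives $\Phi(axb)=\pi(a)\Phi(x)\pi(b)$ for all $a,b\in\cC_F$ and all $x$ (see \cite[Sections 1.5 and 1.6]{BO}).

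Set $c=\Phi(e_{21}\otimes1)$. As $\hat s\,(e_{21}\otimes1)\,\hat s'=\widehat{ss'}$, we have
\[
\Phi(\widehat{ss'})=\pi(\hat s)\,c\,\pi(\hat s'),\qquad s,s'\in\cS_F.
\]
The identities $F=\Lambda-\Lambda F=\Lambda-F\Lambda$ therefore become
\[
R=\lambda-\lambda cR=\lambda-Rc\lambda
\]
on $\cD_\Lambda$. It follows that $1+c\lambda$ and $1-cR$ are inverse to each other, and \eqref{mobius} holds.

Let $X\in\cD_\Lambda$. Since $1+\iota^*\Theta_c\iota\lambda(X)=1+c\lambda(X)$ is invertible, so is $1+A(X)$, and $F_A(X)=\Theta_c\iota R(X)\iota^*$. As $\pi$ is norming,
\[
\|F_A(X)\|=\|F_\Lambda(X)\|,\qquad X\in\cD_\Lambda.
\]
Thus $\cD_\Lambda\subseteq\cD_A$ by \eqref{cayley}. If the inclusion were strict, some $X\in\cD_A$ would be a boundary point of $\cD_\Lambda$. By continuity, $\|F_\Lambda(X)\|=\|F_A(X)\|<1$. So $X$ would belong to the open set $\cD_\Lambda$, a contradiction.
\end{proof}

If $f$ is bianalytic, its derivative at $0$ is an isomorphism of Banach spaces. After composing $f$ with an invertible affine map, which preserves matrix convexity, we may thus assume that $V'=V$, $f(0)=0$ and $f_1=\mathrm{id}_V$. We then say that $f$ is \emph{normalized}. We can now state the main result.

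\begin{thm}\label{main}
Let $f\colon\cD\to\cD'$ be a normalized bianalytic map between matrix convex domains in $\nc V$. There are a Hilbert space $\cL$, a bounded linear map $A\colon V\to B(\cL)$ and a unitary $C\in B(\cL)$ such that $\cD=\cD_A$, $\cD'=\cD_{CA}$ and
\begin{equation}\label{formula}
A(f(X))=A(X)[1-(C-1)A(X)]^{-1},\qquad X\in\cD.
\end{equation}
If one of the domains is a free spectrahedron, $\cL$ can be taken finite dimensional.

If $\cD_1$ contains no complex line, then $v\circ v'=f_2(v,v')$ is an associative product on $V$,
\begin{equation}\label{product}
A(v\circ v')=A(v)(C-1)A(v'),
\end{equation}
and $f(X)=X(1-X)^{-1}$ on all of $\cD$.
\end{thm}

\begin{proof}
Write $\cD=\cD_\Lambda$ and $\cD'=\cD_{\Lambda'}$, using a finite dimensional pencil for any domain that is a free spectrahedron. Both $F=F_\Lambda$ and $G=F_{\Lambda'}\circ f$ are defining functions of $\cD$. Let $\pi_F$ and $\pi_G$ be the representations on $\cK$ given by Theorem \ref{unique}, and put
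\[
R(X)=\pi_F(\hat F(X))=\pi_G(\hat F_{\Lambda'}(f(X))).
\]
Differentiating at $0$ shows that $\pi_F\circ\hat\Lambda=\pi_G\circ\hat\Lambda'$. Call this linear map $\lambda$.

Since $f$ is onto, $\cC_G=\cC_{F_{\Lambda'}}$, and $\pi_G$ is norming for $F_{\Lambda'}$. So Proposition \ref{dilation} applies to both pencils. It yields contractions $c$ and $c'$ on $\cK$ with
\[
R(X)=\lambda(X)[1+c\lambda(X)]^{-1},\qquad\lambda(f(X))=R(X)[1-c'R(X)]^{-1}.
\]
The first equality gives $1-c'R=[1-(c'-c)\lambda][1+c\lambda]^{-1}$. Hence $1-(c'-c)\lambda(X)$ is invertible, and
\begin{equation}\label{lambda}
\lambda(f(X))=\lambda(X)[1-(c'-c)\lambda(X)]^{-1}.
\end{equation}

Set $\cL=\cK\oplus\cK$, $A(v)=\Theta_c\iota\lambda(v)\iota^*$ and $C=\Theta_{c'}\Theta_c^*$. Then $CA(v)=\Theta_{c'}\iota\lambda(v)\iota^*$, so Proposition \ref{dilation} gives $\cD=\cD_A$ and $\cD'=\cD_{CA}$. Because $\iota^*(C-1)\Theta_c\iota=c'-c$, equation \eqref{lambda} implies \eqref{formula}. The assertion on the dimension of $\cL$ follows from Theorem \ref{unique}.

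Assume now that $\cD_1$ contains no complex line, so that $A$ is injective. Evaluating \eqref{formula} at the matrix \eqref{shift} with $k=2$ gives \eqref{product}, which implies that $\circ$ is associative. Next, \eqref{formula} gives
\[
A(f(X))-A(X)=A(f(X))(C-1)A(X)=A(X)(C-1)A(f(X)).
\]
By injectivity, $f(X)-X=f(X)\circ X=X\circ f(X)$. This says that $1+f(X)$ is the inverse of $1-X$, that is, $f(X)=X(1-X)^{-1}$.
\end{proof}

In coordinates, we obtain the conjecture of \cite{AHKM}.

\begin{cor}\label{conj}
Let $f\colon\cD\to\cD'$ be a bianalytic map between bounded free spectrahedra in $g$ variables. After an affine change of variables in the target, there are matrices $A_1,\dots,A_g$ and a unitary $C$, all of the same size, and matrices $\Xi_1,\dots,\Xi_g\in M_g(\C)$ such that $\cD=\cD_A$, $\cD'=\cD_{CA}$,
\[
A_k(C-1)A_j=\sum_s(\Xi_j)_{ks}A_s,\qquad\Xi_k\Xi_j=\sum_s(\Xi_j)_{ks}\Xi_s,
\]
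and, with $x=(x_1,\dots,x_g)$ written as a row,
\[
f(x)=x\Bigl(1-\sum_j\Xi_jx_j\Bigr)^{-1}.
\]
\end{cor}

\begin{proof}
Normalize $f$ and apply Theorem \ref{main}. Put $A_j=A(e_j)$, and define $\Xi_j$ by $e_k\circ e_j=\sum_s(\Xi_j)_{ks}e_s$. The two relations express \eqref{product} and associativity. The formula for $f$ is the identity $f(X)-f(X)\circ X=X$.
\end{proof}

Theorem \ref{main} has a converse, which in finite dimension is due to \cite{AHKM}. We include the short proof. Its hypothesis on $A$ holds whenever $A$ is injective and $V$ is finite dimensional, and also whenever the first level of $\cD_A$ is bounded. In both situations the classification is therefore complete.

\begin{prop}\label{converse}
Let $A\colon V\to B(\cL)$ be bounded, linear and injective, with closed range. Let $C$ be a unitary such that $A(V)(C-1)A(V)\subseteq A(V)$, and define $\circ$ by \eqref{product}. Then the convexotonic map of $(V,\circ)$ is bianalytic from $\cD_A$ onto $\cD_{CA}$.
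\end{prop}

\begin{proof}For $X\in\cD_A$, the operator
\[
1-(C-1)A(X)=[1-CF_A(X)][1+A(X)]
\]
is invertible. The entries of $A(X)[1-(C-1)A(X)]^{-1}$ belong to $A(V)$ for small $X$, hence for all $X\in\cD_A$ by the identity theorem. So \eqref{formula} defines a fully matricial map $f$, and $f(X)=X(1-X)^{-1}$ as above. We have
\[
1+CA(f(X))=[1+A(X)][1-(C-1)A(X)]^{-1},
\]
and therefore $F_{CA}(f(X))=CF_A(X)$. Thus $f(\cD_A)\subseteq\cD_{CA}$. The pair $(CA,C^*)$ satisfies the same hypotheses, with the product $-\circ$. It produces the map $X\mapsto X(1+X)^{-1}$ from $\cD_{CA}$ to $\cD_A$, which is the inverse of $f$.
\end{proof}

We turn to changes of variables whose source is not convex.

\begin{thm}\label{change}
Let $f$ be a bianalytic map from a free semialgebraic domain $\cG$ onto a matrix convex domain $\cD$. Then $\cD$ is a free spectrahedron. If $\cD_1$ contains no complex line, in particular if $\cG_1$ is bounded, then $f$ is rational. In that case, any other bianalytic map from $\cG$ onto a matrix convex domain is obtained by composing $f$ with affine maps and a convexotonic map.
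\end{thm}

\begin{proof}
We may assume that $f$ is normalized. Write $\cD=\cD_\Lambda$, where $\Lambda$ may act on an infinite dimensional space. Then $E=F_\Lambda\circ f$ is a defining function of $\cG$, and $\cC_E=\cC_{F_\Lambda}$. Theorem \ref{rational} provides a finite dimensional norming representation $\pi$ for which $R(X)=\pi(\hat E(X))$ is rational. Since $f$ is onto, $\pi$ is norming for $F_\Lambda$ as well. By Proposition \ref{dilation}, $\cD=\cD_A$ for a matrix-valued linear map $A$, and
\[
\lambda(f(X))=R(X)[1-cR(X)]^{-1},\qquad X\in\cG.
\]
If $\cD_1$ contains no complex line, then $A$ is injective, and so is $\lambda$. Applying a linear left inverse of $\lambda$ shows that $f$ is rational. If $\cG_1$ is bounded, then $\cD_1$ contains no complex line, by Liouville's theorem applied to $f^{-1}$. The last assertion is Theorem \ref{main}.
\end{proof}

We do not address the problem of deciding, from the polynomial $p$, whether such a map exists. We finish with a few consequences of Theorem \ref{main}.

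\begin{remark}\upshape
In items (1)--(3), $f\colon\cD\to\cD'$ is a normalized bianalytic map between matrix convex domains without complex lines.
\begin{enumerate}
\item Like the reciprocal Cauchy transform of the arcsine law in \cite{BPV}, the map $f$ embeds in a flow, namely $f^{[t]}(X)=X(1-tX)^{-1}$. If $(V,\circ)$ has a unit, then on invertible elements $\phi(X)=X^{-1}$ solves the Abel equation $\phi(f^{[t]}(X))=\phi(X)-t$.

When $A$ has closed range, the flow passes through matrix convex domains. Indeed, for $0\le t\le1$ the operator $c_t=1+t(C-1)$ is a contraction. The pair $(\iota A\iota^*,\Theta_{c_t})$ satisfies \eqref{product} for the product $t\circ$, and $\cD_{\iota A\iota^*}=\cD$. So Proposition \ref{converse} applies.

\item If $\cD'_n$ is bounded, then $(1-X)^{-1}=1+f(X)$ is bounded on $\cD_n$. Hence $1-X$ is invertible on $\overline{\cD_n}$, and $f$ extends holomorphically across the whole boundary of $\cD_n$.

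\item The map $f$ is a polynomial exactly when $(V,\circ)$ is nilpotent. If $\dim V=g$, its degree is then at most $g$. If $g=1$, then $f$ is always a linear fractional transformation. Thus no other conformal map between convex planar domains lifts to a bianalytic map between matrix convex domains.

\item A proper fully matricial map between domains in the same finite number of variables is bianalytic \cite{HKM1}. So Corollary \ref{conj} and Theorem \ref{change} also hold for such maps.

\item Convexity of the target cannot be dropped from Theorem \ref{main}. The reciprocal Cauchy transform $\sqrt{X^2-2}$ of the scalar arcsine law is bianalytic from the matrix upper half-plane onto its range, and it is not rational.
\end{enumerate}
\end{remark}

\end{document}
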